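\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{lem}{Lemma}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\d{{\rm d}}
\def\un{\underline}

\begin{document}

\title{\bf On the Laurent polynomial moment problem.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

This paper is devoted to the ``Laurent polynomial moment problem'':
{\it given a Laurent polynomial $L(z)$, to find the space $Z(L)$ of all
Laurent polynomials $Q(z)$ for which
$$\int_{S^1}L^i(z)\,\d Q(z)=0 \eqno(*)$$
for every $i\geq 0$.}
For $z=e^{i\theta}$ this is the trigonometric moment problem, which
expresses the first order center conditions for the periodic Abel equation.

Its prototype, with polynomials $P,Q$ and a segment $[a,b]$ in place of
$S^1$, is due to Briskin, Fran\c coise and Yomdin \cite{bfy}.
Pakovich \cite{p0} proved that if $P$ is indecomposable, then each solution
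is a polynomial in $P$. For general $P$ this fails even after $P$ is replaced
by a right factor \cite{p1}. The polynomial problem was then solved
completely by Pakovich and Muzychuk \cite{pm}, and in explicit form by
Pakovich \cite{p3}.

Much less has been known for Laurent polynomials. The case of a single pole
is treated in \cite{p4}, so we always assume that $L$ is {\it proper}, that is,
has poles at both $0$ and $\infty$. There are two evident sources of solutions.
If $L=L_1(z^d)$, then the terms of $Q$ with exponents not divisible by $d$
do not affect $(*)$, and the remaining terms give the same problem for $L_1$.
It is therefore enough to consider {\it reduced} $L$, those which are not of
this form for any $d>1$. If $L=A(W)$, where $A$ is a polynomial and $W$ is a
Laurent polynomial, then $\C[W]\subset Z(L)$.

The problem was solved in \cite{p4} for doubly transitive monodromy groups.
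Pakovich, Pech and Zvonkin \cite{ppz} found an $L$ of degree 10 with solutions
which come from neither source. \'Alvarez, Bravo and Christopher \cite{abc}
examined the degrees up to 30 by computer and found further such examples.
They conjectured that there are none if $L$ is real on $S^1$, and verified this
for trigonometric polynomials of degree at most 15 or of prime degree.

We solve the problem for every $L$ and prove this conjecture. The answer involves
one infinite series. Let $r\geq 3$, $0<s<r$, $\gcd(r,s)=1$, $\kappa\neq 0$.
Set $F(x)=(x-1)^r/x^s$ and
$E_{r,s,\kappa}(z)=F(x_1)+F(x_2)$, where $x_1,x_2$ are the roots of
$$x^2-(1+z^r-\kappa z^s)\,x+z^r=0. \eqno(1)$$
This is a Laurent polynomial of degree $r^2$. For instance,
$$E_{3,1,\kappa}=z^6-2\kappa z^4-3z^3+\kappa^2z^2+\kappa z+3+\kappa z^{-2}-z^{-3}.$$
First of all, the theorem of \cite{p0} extends to functions with two poles and to
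arbitrary paths.

\vskip 0.2cm
\noindent{\bf Theorem 1.} {\it Let $L$ be an indecomposable proper Laurent
polynomial, and let $\gamma$ be a path in $\C\setminus\{0\}$ other than a
contractible loop. If a Laurent polynomial $Q$ satisfies $\int_\gamma L^i\d Q=0$
for $i\geq 0$, then $Q$ is a polynomial in $L$, unless $\deg L\in\{10,16\}$ or
$L(cz)=\alpha E_{r,s,\kappa}(z)+\beta$ for some constants $c,\alpha,\beta$.}
\vskip 0.2cm

Our main result removes the assumption of indecomposability.

\vskip 0.2cm
\noindent{\bf Theorem 2.} {\it Let $L$ be a reduced proper Laurent polynomial.
After a change $z\to cz$ one of the following holds, with polynomials $A$, $S$.
\begin{itemize}
\item[1)] $L=A(W)$, where $W$ is indecomposable, and $Z(L)=\C[W]$.
\item[2)] $L=A(W^2)$, where $W=(z-1/z)\,S(z+1/z)$, and
$$Z(L)=\C[z+1/z]+\C[W].$$
\item[3)] $L=A(E)$, where $E=E_{r,s,\kappa}$, and $Z(L)=Z(E)$.
\item[4)] $L=A(E)$, where $\deg E\in\{10,16,24\}$, and $Z(L)=Z(E)$.
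\end{itemize}}
\vskip 0.2cm

In the real case there are no exceptions.

\vskip 0.2cm
\noindent{\bf Theorem 3.} {\it Let $P(\theta)$ be a real trigonometric polynomial
with least period $2\pi$. Then the real trigonometric polynomials $Q$ such that
$\int_0^{2\pi}P^i\d Q=0$ for $i\geq 0$ are described in one of two ways.
\begin{itemize}
\item[1)] $P=A(W)$ for a real trigonometric polynomial $W$, and the solutions are
the polynomials in $W$.
\item[2)] After a shift of $\theta$ we have $P=A(W^2)$, where
$W=\sin\theta\,S(\cos\theta)$, and the solutions are the sums
$Q_1(\cos\theta)+Q_2(W)$.
\end{itemize}
Here $A,S,Q_1,Q_2$ are real polynomials.}
\vskip 0.2cm

It remains to give $Z(E)$ in cases 3) and 4) of theorem 2. For a proper $L$, let
$\Phi_k(x,y)$ be the irreducible factors of the numerator of $L(x)-L(y)$, and set
$d_k=\deg_y\Phi_k$. Let $\theta_k$ be the number of roots $y$ of $\Phi_k(x,y)$
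which tend to $\infty$ as $x\to\infty$, minus the number of those which tend to
$\infty$ as $x\to 0$. Define
$$(\Theta_kR)(x)=\sum_{\Phi_k(x,y)=0}R(y),\qquad
\Pi=\Big(\sum_k\frac{\theta_k^2}{d_k}\Big)^{-1}\sum_k\frac{\theta_k}{d_k}\,\Theta_k.$$

\noindent{\bf Theorem 4.} {\it {\rm a)} $Q\in Z(E_{r,s,\kappa})$ if and only if the
sum of $Q(z)$ over the $r$ roots $z$ of {\rm (1)}, as a function of $x$, is a
polynomial in $F(x)+\kappa^r/F(x)$.

{\rm b)} For every proper $L$, the space $Z(L)$ consists of the functions
$R-\Pi R$, where $R$ is an arbitrary Laurent polynomial.}
\vskip 0.2cm

By a), $z$ is a solution for $E_{r,s,\kappa}$ if $s\leq r-2$, and $1/z$ is one if
$s\geq 2$. We do not list the functions $E$ of case 4) individually; for each of
them b) gives all solutions. The degree 24 is attained (section 2.7).

Finally, the second theorem of \cite{p0} derives the composition condition from the
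vanishing of $\int_a^bP^iQ^j\d Q$ for $j\leq d_a+d_b-2$, where $d_a,d_b$ are the
multiplicities of $P$ at $a,b$. This bound can be lowered to 1, which by
\cite{p1} is best possible.

\vskip 0.2cm
\noindent{\bf Theorem 5.} {\it Let $P,Q$ be non-constant complex polynomials and
$a\neq b$. If $\int_a^bP^iQ^j\d Q=0$ for $i\geq 0$ and $j=0,1$, then $P,Q\in\C[W]$
for a polynomial $W$ with $W(a)=W(b)$. Likewise, if $P$ is as in theorem 3 and a
real trigonometric polynomial $Q$ satisfies these equalities on $[0,2\pi]$, then
$P$ and $Q$ are polynomials in one trigonometric polynomial.}
\vskip 0.2cm

The translation of $(*)$ into the language of permutation modules is taken from
\cite{pm}, \cite{p4}, \cite{abc}, and the idea of using Schur rings from \cite{pm}.
We rely on the description of double decompositions of Laurent polynomials
\cite{p2}, \cite{z}, and on a theorem of M\"uller \cite{mu} which depends on the
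classification of finite simple groups. The monodromy groups behind the series
$E_{r,s,\kappa}$ appear in \cite{mu}; coverings of this kind are studied in \cite{nz}.

\section{Proofs.}

\subsection{Lemmata about branches of $L^{-1}(t)$ and proof of theorem 4.}
Let $L$ have poles of order $n$ at $\infty$ and $m$ at $0$. Let $\Omega$ be the set
of branches of $L^{-1}(t)$ near a large positive $t$, and $G$ the monodromy group.
The loop around infinity gives $\sigma\in G$ with two cycles $\Omega_\infty$,
$\Omega_0$, of lengths $n$, $m$. Equip $\C^\Omega$ with the standard bilinear form.
Let $v\in\C^\Omega$ be equal to $m$ on $\Omega_\infty$ and to $-n$ on $\Omega_0$, and
let $V$ be the $G$-module generated by $v$. Put $\vec Q(t)=(Q(x(t)))_{x\in\Omega}$.

\begin{lem}
{\rm a)} $V$ is irreducible and occurs in $\C^\Omega$ once. This is true for any
transitive group containing a permutation with two cycles.

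{\rm b)} The following are equivalent: $Q\in Z(L)$; the sum of $Q(x(t))$ over
$\Omega_0$, or over $\Omega_\infty$, is a polynomial;
$\langle v,\vec Q(t)\rangle\equiv 0$; $\vec Q(t)\perp V$ for all $t$.
\end{lem}

\noindent{\it Proof.} a) Split the space of vectors with zero sum into irreducible
modules. Its $\sigma$-fixed vectors are the multiples of $v$. So exactly one summand has a
non-zero fixed vector, and this summand is $V$.

b) (Cf. \cite{abc}.) For large $t$ the integral
$\frac1{2\pi i}\int_{S^1}Q\,\d L/(L-t)$ equals the sum over $\Omega_0$ plus the residue
at $0$, which is a polynomial in $t$. The integral vanishes at infinity, and its Taylor
coefficients there are non-zero multiples of the moments $(*)$, $i\geq1$.
The sum over all of $\Omega$ is always a polynomial. Thus the first two conditions
are equivalent and follow from the third. If they hold, then
$\langle v,\vec Q\rangle$ is single-valued. It is then equal to its average over $G$,
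which is zero, and analytic continuation gives $\vec Q\perp V$. \qed

\vskip 0.2cm
In particular, if $V$ consists of all vectors with zero sum, as happens for doubly
transitive $G$, then $Z(L)=\C[L]$.

\vskip 0.2cm
\noindent{\it Proof of theorem 4.} b) The factors $\Phi_k$ correspond to the orbits
of $G$ on $\Omega\times\Omega$. The adjacency matrices $A_k$ of these orbits form a
basis of the commutant of $G$. The operator $\Theta_k$ preserves Laurent polynomials,
and the vector of $\Theta_kR$ is $A_k\vec R$. Applying $A_k$ to the indicator of
$\Omega_\infty$ we find $A_kv=\theta_kv$, so $A_k=\theta_k$ on $V$. Let $e$ be the
orthogonal projector onto $V$. The sum of its entries over the $k$-th orbit is
${\rm tr}(A_ke)=\theta_k\dim V$. Hence $e$ is proportional to
$\sum(\theta_k/d_k)A_k$, and the factor is found from $ev=v$. So $\Pi$ acts on the
vectors $\vec R$ as $e$. By lemma 1, $Z(L)$ is the kernel of the projector $\Pi$.

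Note that the same argument lets any $G$-endomorphism of $\C^\Omega$ act on Laurent
polynomials. Note also that, for a regular value $t$, the vectors $\vec Q(t)$, $Q\in Z(L)$,
fill $V^\perp$.

a) The function $F$ has a zero of order $r$, poles of orders $s$ and $r-s$, and one
more critical point, which is simple. Its monodromy group is generated by an $r$-cycle
and a transposition, and it equals $S_r$ because $\gcd(r,s)=1$.

The roots of (1) satisfy $x_1x_2=z^r$ and $(x_1-1)(x_2-1)=\kappa z^s$, so
$F(x_1)F(x_2)=\kappa^r$. As $z\to\infty$, one root is asymptotic to $z^r$ and the other
tends to 1. Write $t=y+\kappa^r/y$ with $y$ large. Then the $r(r-s)$ large roots of
$E_{r,s,\kappa}(z)=t$ are the roots $z$ of (1), where $x$ runs over the $r-s$ large roots
of $F(x)=y$. Denote by $Q^\sharp(x)$ the sum in the statement. By lemma 1, $Q$ is a solution
if and only if the sum of $Q^\sharp$ over these $r-s$ branches of $F^{-1}(y)$ is a polynomial
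in $t$. If so, the action of $S_r$ shows that all $r$ branches give the same value of
$Q^\sharp$, and therefore $Q^\sharp$ is a polynomial in $t$. The converse is clear. \qed

\begin{lem}
Let $\gamma$ be a path in $\C\setminus\{0\}$ other than a contractible loop.
If $\int_\gamma L^i\d Q=0$ for $i\geq 0$, then $Q\in Z(L)$.
\end{lem}

\noindent{\it Proof.} As in \cite{p4}, take a star of smooth arcs $\gamma_j$ joining a
regular value of $L$ to the finite critical values and to the images of the ends of $\gamma$.
Its preimage is a deformation retract of $\C\setminus\{0\}$, so we may assume that $\gamma$
lies in this preimage. Then there are $f_j\in\Z^\Omega$ such that
$$\int_\gamma L^i\d Q=\sum_j\int_{\gamma_j}t^i\langle f_j,\vec Q\,'(t)\rangle\,\d t,\qquad
\int_\gamma\frac{\d z}z=\sum_j\int_{\gamma_j}\d\log\prod_{x\in\Omega}x(t)^{f_j(x)}.$$
The Cauchy integral over the star with densities $\langle f_j,\vec Q\,'\rangle$ vanishes near
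infinity, hence everywhere off the star. So its jumps $\langle f_j,\vec Q\,'\rangle$ vanish.

Suppose that some $f_j$ is not orthogonal to $V$. By lemma 1 the module generated by $f_j$
contains $v$. Then $\langle v,\vec Q\rangle$ is constant, so the sum over $\Omega_0$ is a
polynomial and $Q\in Z(L)$.

Suppose that all $f_j\perp V$. The algebraic function $\prod x(t)^{f_j(x)}$ has no zeros or
poles over finite $t$. At infinity its branches grow like $t$ to the powers
$\langle gf_j,v\rangle/nm=0$, $g\in G$. So it is constant, and $\int_\gamma \d z/z=0$.
This contradicts the choice of $\gamma$. \qed

\subsection{Lemma about right factors.}
The block systems of $G$ correspond to the right factors of $L$, taken up to M\"obius
transformations. By looking at the poles one sees that there are two kinds. Either the blocks
lie inside the cycles of $\sigma$ and the factor is $z^d$, or $\sigma$ permutes the blocks
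cyclically and $L=A(W)$ with a polynomial $A$ and a proper $W$. If $L$ is reduced, then
all right factors of degree greater than one are of the second kind, and they are reduced too.
For $C\subset\Omega$ let $v_C$ be equal to $v$ on $C$ and to zero elsewhere.

\begin{lem}
Let $L$ be reduced.

{\rm a)} $L$ has at most one right factor of each degree.

{\rm b)} If $L$ has no right factor of degree two, then it has only one indecomposable
right factor.

{\rm c)} If $L=A(W)$, $C$ is a corresponding block, and $v_C\in V$, then $Z(L)=Z(W)$.
\end{lem}

\noindent{\it Proof.} a) If $\deg A=\nu$, then a block is the union of a cycle of $\sigma^\nu$
in $\Omega_\infty$ and one in $\Omega_0$. If there are two such block systems, then these cycles
are intersections of blocks, hence blocks, hence points. So both factors have degree two, and $L$ is
invariant under two different involutions $z\to c/z$. Their composition shows that $L$ is not reduced.

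b) We use \cite[Theorem 1.5]{z}; see also \cite{p2}. It shows that any two right factors of a
Laurent polynomial have, up to order and M\"obius transformations, the form $H_1\circ H$,
$H_2\circ H$, where $H$ is a Laurent polynomial and $H_2$ either is a polynomial or has a right
factor of degree two. For different indecomposable factors, $\deg H=1$. If $H_2$ were a polynomial,
then $H_2\circ H$ would be totally ramified at $0$ or at $\infty$, whereas a proper Laurent
polynomial takes the same value at these two points. So $L$ has a right factor of degree two.

c) Clearly $Z(W)\subset Z(L)$. If $Q\in Z(L)$, then $\langle v_C,\vec Q\rangle\equiv 0$, which is
the criterion of lemma 1 for $W$. \qed

\subsection{Lemma about Schur rings.}
Let $\Delta=\Delta_0\times\langle\psi\rangle$, where $\Delta_0$ is a finite cyclic group and $\psi$
has order two. For $X\subset\Delta$ put $\un X=\sum_{\chi\in X}\chi\in\Z[\Delta]$. Suppose that
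$\Delta$ is partitioned into {\it classes}, and call unions of classes {\it admissible}. Assume that
\begin{itemize}
\item $\{1\}$ and $\Delta_0$ are admissible;
\item each class is stable under $\chi\to\chi^k$ for all $k$ prime to $|\Delta|$;
\item the elements $\un X$, for admissible $X$, span a ring.
\end{itemize}
Then the coefficients of a product of such elements are constant on each class. Hence products of
admissible sets, and subgroups generated by admissible sets, are admissible. So is the stabilizer
$\{\chi:\chi X=X\}$ of an admissible set, since the coefficient of $\chi$ in $\un X^2$ is
$|X\cap\chi X|$.

\begin{lem}
If the class $X$ of $\psi$ generates $\Delta$, then no other class does.
\end{lem}

\noindent{\it Proof.} We use induction on $|\Delta_0|$, the case $\Delta_0=1$ being trivial.
Let $Y\neq X$ be a generating class; it lies in $\Delta_0\psi$. Choose a minimal non-trivial
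admissible subgroup $H\subset\Delta_0$, of odd order if possible.

For classes $Y_1,Y_2$ the admissible sets $Y_1H$, $Y_2H$ are equal or disjoint. The images of the
classes therefore form a partition of $\Delta/H$ with the same three properties. By induction $XH=YH$.
Let this set consist of $c$ cosets of $H$. The coefficients of $\un X\,\un H$ and $\un Y\,\un H$
show that each of these cosets meets $X$ in the same number $\alpha$ of elements, and $Y$ in the
same number $\beta$. Here $\alpha+\beta\leq|H|$.

Next we apply Schur's argument with $p$-th powers (cf. \cite[\S 23]{wi}). Let $C\subset H$ have prime
order $p$, and let $Y'$ be a class which is not a union of cosets of $H$. The stabilizer of $Y'$ meets
$H$ trivially, by minimality. So $Y'$ contains {\it split} elements, that is, elements $y$ with
$yC\not\subset Y'$. Two elements of $Y'$ have the same $p$-th power exactly when their ratio is in $C$.
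Since $\un Y'^{\,p}\equiv\sum_{y\in Y'}y^p \pmod p$, the $p$-th powers of the split elements form an
admissible set. Let $D$ be the admissible subgroup which they generate. If $p^2$ divides the order
of $y$, then $yC$ consists of generators of $\langle y\rangle$ and $y$ is not split. Hence
$p\nmid|D|$.

Suppose that $|H|$ is odd, and take $Y'=X$. A split element lies in $DC\subset DH$. So $X\subset DH$
and $DH=\Delta$. As $|H|$ is odd, $\psi\in D$. Then $X\subset D$ and $D=\Delta$, contrary to $p\nmid|D|$.

Suppose that $|H|$ is even, and take $p=2$, $C=\{1,h\}$. By the choice of $H$ we always have $D=1$,
so every split element satisfies $y^2=1$. Each class in $H\setminus\{1\}$ has a split element, which
must be $h$. Hence $H\setminus\{1\}$ is one class. Each of $X$, $Y$ has exactly one split element,
namely $\psi$ and $\psi h$. Therefore $|X\cap\chi X|=|X|-1$ for $\chi=h$, and so for all
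$\chi\in H\setminus\{1\}$. Summation over $H$ gives
$$c\,\alpha\,(|H|-\alpha)=|H|-1 .$$
Thus $c=1$ and $\alpha\in\{1,|H|-1\}$. The same is true of $\beta$. Since $\alpha+\beta\leq|H|$, one
of $X,Y$ is a single involution, which cannot generate $\Delta$. \qed

\subsection{Proof of theorem 2: the case of a right factor of degree two.}
After a change $z\to cz$, the function $L$ is a polynomial in $z+1/z$. The involution
$\iota:x\to1/x$ of $\Omega$ commutes with $G$. The group $\hat G=\langle G,\iota\rangle$ contains the
regular abelian subgroup $\Gamma=\langle\sigma\rangle\times\langle\iota\rangle$. Identify $\Omega$ with
$\Gamma$. The character group $\Delta$ of $\Gamma$ is then a basis of $\C^\Omega$. We have
$\Delta=\Delta_0\times\langle\psi\rangle$, where $\Delta_0$ consists of the characters trivial on
$\iota$, and $\psi$ is proportional to $v$.

Every $\hat G$-submodule is spanned by a subset of $\Delta$, so $\C^\Omega$ is multiplicity free.
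Consequently the sums $\un X$, over the subsets spanning irreducible submodules, form a basis of the
functions invariant under the stabilizer of $1\in\Gamma$ in $\hat G$. These functions form a ring.
Galois conjugation permutes the subsets by the maps $\chi\to\chi^k$. Taking the union over each Galois
orbit we obtain classes as in section 2.3. The module $V$ is $\hat G$-invariant, irreducible and defined
over $\mathbb Q$, so it is spanned by the class $X$ of $\psi$.

An admissible subgroup $H\neq\Delta$ spans the space of functions constant on the blocks of a non-trivial
block system of $\hat G$. If $\psi\in H$, these blocks lie inside the cycles of $\sigma$, which is
impossible as $L$ is reduced. So $X$ generates $\Delta$. By lemma 4, the set $\Delta\setminus X$ is the
union of the proper admissible subgroups.

Let $H_1,H_2$ be two such subgroups not contained in $\Delta_0$. Since $\psi\notin H_i$, the Sylow
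2-subgroup of $H_i$ is cyclic, with a generator $\chi_i\psi$, where $1\neq\chi_i\in\Delta_0$. If $\chi_1$
had smaller order than $\chi_2$, then the admissible subgroup $H_1(H_2\cap\Delta_0)$ would contain $\psi$
but not $\chi_2$, which is impossible. So the Sylow 2-subgroups coincide, and $H_1H_2$ is again proper.
Hence $\Delta\setminus X$ is either $\Delta_0$ or $\Delta_0\cup H_1$ for a single subgroup
$H_1\not\subset\Delta_0$.

In the first case $Z(L)=\C[z+1/z]$ by lemma 1. In the second case let $L=A_1(W)$ be the decomposition given
by $H_1$. Its block system is $\iota$-invariant, and $\iota$ moves its blocks. So $W$ can be normalized by
$W(1/z)=-W(z)$. Then $W=(z-1/z)S(z+1/z)$ and $A_1$ is even. If $Q\in Z(L)$, then the vector of
$Q(z)-Q(1/z)$ lies in the span of $H_1\setminus\Delta_0$, so $Q(z)-Q(1/z)\in\C[W]$. This gives case 2).

\subsection{Proof of theorem 2: the case of a product action.}
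In sections 2.5--2.7, $L$ has no right factor of degree two. Replacing $L$ by a right factor with the same
solutions and the least possible degree, we assume that $L$ is {\it minimal}. By lemma 3 this implies
$$v_C\notin V\quad\hbox{for each block $C$ with }1<|C|<|\Omega|. \eqno(2)$$
Write $L=A(W)$, where $W$ is the unique indecomposable right factor, $N=\deg W\geq3$, $\nu=\deg A$. Let $B$
denote a block of $W$, and $G_W$ the primitive group induced on $B$, that is, the monodromy group of $W$.
Let $K\lhd G$ be the kernel of the action on the $\nu$ blocks. It contains $\sigma_0=\sigma^\nu$, which
has two cycles on each block. So $K$ induces on $B$ a non-trivial, and hence transitive, normal subgroup
$\bar K$ of $G_W$. We shall use repeatedly that $V$ is stable under the isotypic projectors of any subgroup
of $G$.

We need the following consequences of the list of M\"uller \cite[Theorem 3.3]{mu}.
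{\it A primitive group of degree $N$ containing a permutation with two cycles, of lengths
$n_0\leq N-n_0$, is of one of three types.
\begin{itemize}
\item[(I)] An affine group, $N=p^e$. It is doubly transitive unless $N=16$ or it is
$AGL_1(p)\wr S_2$ with $p$ odd. If $n_0>1$, then either $p$ is odd and the linear part contains $-1$,
or $N\in\{4,8,16\}$, or the group is $AGL_e(2)$.
\item[(II)] $S_r\wr S_2$ or $PGL_2(r-1)\wr S_2$ in the product action, $N=r^2$, $r\geq5$.
\item[(III)] $A_5$ or $S_5$ with $N=10$, or an almost simple group with a doubly transitive socle.
This socle is $A_N$, $PSL_2(N-1)$, $M_{11}$ $(N=12)$, $M_{12}$, $M_{22}$, $M_{24}$, $PSL_3(4)$
$(N=21$, $n_0=7)$, or $PSL_e(q)$ acting on the projective space $(e\geq4$ even, $q$ odd, $n_0=N/2)$.
\end{itemize}}

We say that we are in the {\it product case} if $G_W$ preserves a decomposition $B=B_1\times B_2$ with
$|B_1|=|B_2|=r\geq3$, and $\sigma_0$ does not interchange the factors. This is so if $G_W$ is of type (II)
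or is $AGL_1(p)\wr S_2$ with $p$ odd. Indeed, the square of a permutation interchanging the factors has at least $r$
cycles, while $\sigma_0^2$ has at most four. For $p=3$ the linear part of $\sigma_0$ is a reflection, and
its two eigenlines give a suitable decomposition.

\begin{lem}
In the product case $\nu=1$, and $L(cz)=\alpha E_{r,s,\kappa}(z)+\beta$ for suitable parameters.
\end{lem}

\noindent{\it Proof.} Since $\sigma_0$ has two cycles on $B$, we may assume that it is an $r$-cycle on
$B_2$ and has cycles of lengths $s$, $r-s$ on $B_1$, where $\gcd(r,s)=1$ and $W$ has a pole of order $rs$
at zero.

The index of a permutation is its degree minus the number of its cycles. By the Riemann--Hurwitz formula,
the finite branch cycles of $w=W(z)$ have total index $r^2$. A permutation interchanging the factors fixes
at most $r$ points, so its index is at least $(r^2-r)/2$. The number of such branch cycles is even and
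positive, and therefore equals two. After an affine change of $w$, the action on $\{B_1,B_2\}$ defines the
covering $w=y+1/y$.

The action on $B_1\sqcup B_2$ defines a curve $\mathcal X$ of degree $r$ over the $y$-line. A generic point
$z$ is an unordered pair $x_1,x_2\in\mathcal X$ lying over $y$ and $1/y$. If $\omega$ is a holomorphic
differential on $\mathcal X$, then $\omega(x_1)+\omega(x_2)$ is holomorphic on the $z$-sphere, hence zero.
So $\omega$ is the same at all $x_1\in B_1$. It thus comes from the $y$-line, and vanishes. Hence $\mathcal X$
is rational, and the action of $\sigma_0$ shows that $y=\alpha F(x)$ in a suitable coordinate $x$.

The functions $x_1x_2$ and $(x_1-1)(x_2-1)$ of $z$ have no zeros or poles in $\C\setminus\{0\}$, so they are
monomials. As $z\to\infty$, one of the $x_i$ grows like $z^r$ and the other tends to 1. After scaling $z$ we
have $x_1x_2=z^r$, and then $\alpha^2F(x_1)F(x_2)=1$ gives $(x_1-1)(x_2-1)=\kappa z^s$. Thus
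$W=\alpha E_{r,s,\kappa}$.

It remains to prove that $\nu=1$. The $2\nu$ factors of all the blocks correspond to the branches of the
function inverse to $A(y+1/y)$. Let $K_1$ be the kernel of the action of $G$ on them. It contains $\sigma_0$
and induces on $B_1$ a normal subgroup of the monodromy group $S_r$ of $F$. This subgroup is $S_r$, or $A_r$
with $r\geq4$. So the functions with zero sum on $B_1$ form an irreducible $K_1$-module, which contains $v_B$.
Each of the $2\nu$ factors carries such a module. If these modules are pairwise non-isomorphic, then
$v_B\in V$, and $\nu=1$ by (2).

Otherwise isomorphism defines a non-trivial block system for $A(y+1/y)$. The element $\sigma_0$ has a non-zero fixed vector
in the module of $B_1$ and none in that of $B_2$. So this system corresponds to a right factor $y^k$, $k>1$.
The stabilizer of the class of $B_1$ acts by conjugation on the group induced by $K_1$ on $B_1$, and it
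preserves the permutation character. Such automorphisms of $A_r$ or $S_r$ are induced by unique elements of
$S_r$. Hence the action of the stabilizer of $B_1$ on $B_1$ extends to the stabilizer of its class. This means
that the covering $y=\alpha F(x)$ is a pull-back under $y\to y^k$. Its critical values in $\C\setminus\{0\}$
must then be invariant under multiplication by $e^{2\pi i/k}$. But there is exactly one such value. \qed

\subsection{Proof of theorem 2: the case of a primitive kernel.}

\begin{lem}
If $\bar K$ is primitive and we are not in the product case, then $\nu=1$.
\end{lem}

\noindent{\it Proof.} By lemma 1 the $K$-module $V_B$ generated by $v_B$ is irreducible. Suppose that
$\nu>1$. By (2) the number $k$ of blocks $B'$ with $V_{B'}\cong V_B$ is at least two. Since $\sigma$ permutes
the modules $V_B$ cyclically, these blocks form an orbit of $\tau=\sigma^{\nu/k}$. Put $B'=\tau B$.

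Non-trivial normal subgroups of $\bar K$ are transitive, so $\bar K$ is faithful on $V_B$. Hence $K$ has the
same kernel on $B$ and on $B'$, and $\tau$ induces an automorphism $\varphi$ of $\bar K$.

The relation $K_x=K_y$ between point stabilizers is a $G$-invariant equivalence on $\Omega$. It separates the
points of $B$, because $\bar K$ is primitive and not regular. Since $W$ is the only indecomposable right
factor, this relation is trivial. Let $\ell\geq N/2$ be the order of $\sigma_0$, and let $x\in B$. We obtain:
\begin{itemize}
\item[(i)] $K_x$ fixes no point of $B'$, so $\varphi$ does not permute the point stabilizers of $\bar K$ on $B$;
\item[(ii)] $\varphi$ has the same order as $\tau$, namely $k\ell\geq N$.
\end{itemize}
Moreover, $\C^B$ and $\C^{B'}$ have a non-trivial constituent in common, and so
\begin{itemize}
\item[(iii)] $K_x$ is intransitive on $B'$.
\end{itemize}

By (i) and (iii), no element of $K_x$ has the cycle type $(1,N-1)$ on $B'$. In particular $\sigma_0$ has no
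fixed point. Further, $\bar K$ cannot be doubly transitive with $N-1$ a prime power. Indeed, an orbit of $K_x$
on $B'$ has size $d$ with $2\leq d\leq N-2$. Its $N$ translates cover all pairs of points equally often, so
$N-1$ divides $d(d-1)$, which is impossible. We now go through the list for $\bar K$.

Type (I). The translation group is regular on $B'$ as well. If $p$ is odd, then the central element $-1$ of
$\bar K_x$ has a unique fixed point on $B'$, contrary to (i). If $\bar K=AGL_e(2)$, then a Singer cycle of
$\bar K_x$ has odd order and so has the type $(1,N-1)$ on $B'$. The degrees 4 and 8 were excluded above.

Let $N=16$. An automorphism of $\bar K$ which is trivial on the translations is also trivial modulo them, and so has
order at most two. Elements of $GL_4(2)$ have order 15 or at most 7. Hence (ii) gives $k\ell=30$.
The two cycle lengths of $\sigma_0$ divide $\ell$ and have sum 16, so they are 1 and 15. This is excluded.

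Type (II). Then $G_W$ has the same socle, and we are in the product case.

Type (III). The socles $A_6$, $PSL_2(N-1)$, $M_{11}$, $M_{12}$, $M_{24}$ are excluded because $N-1$ is a prime
power. For the other $A_N$, for $M_{22}$, and for $A_5$ in degree 10, every automorphism permutes the point
stabilizers, contrary to (i). For $PSL_3(4)$ we have $k\ell\geq28$, whereas its automorphisms have order at
most 21 \cite{at}.

Finally, let the socle be $PSL_e(q)$, $q=p^f$, $\ell=N/2$. By Zsigmondy's theorem $p^{ef}-1$ has a primitive prime
divisor. It exceeds $ef$ and divides $\ell$, so a power of $\sigma_0$ of this order lies in $PSL_e(q)$. We may
identify the vector space with $\F=\F_{q^e}$ so that this power is the multiplication by an element $\varepsilon$ of the same order,
with $\F=\F_p(\varepsilon)$. Since $\sigma_0\in P\Gamma L_e(q)$ commutes with $\varepsilon$, it lies in
$\F^*/\F_q^*$. By (i), $\varphi$ is the product of some $g\in P\Gamma L_e(q)$ and of the inverse transpose with
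respect to the trace form. The latter inverts $\F^*/\F_q^*$. As $\varphi$ fixes $\varepsilon$, conjugation by $g$
induces the automorphism of $\F$ which inverts $\varepsilon$, that is, the power $q^{e/2}$. Now
$\varphi(\sigma_0)=\sigma_0$ shows that $\ell$ divides $q^{e/2}+1$. But $N/2>q^{e/2}+1$ for $e\geq4$. \qed

\vskip 0.2cm
Thus $L=W$ in this case. By the list, either $G$ is doubly transitive and $Z(L)=\C[L]$, or
$\deg L\in\{10,16\}$.

\subsection{Proof of theorem 2: the case of an imprimitive kernel.}
Assume that $\bar K$ is imprimitive and that we are not in the product case. In type (III) the socle is primitive,
so $G_W$ is affine. By Clifford's theorem its translation group is a sum of $j\geq2$ irreducible
$\bar K$-modules of the same size $q$, and $\sigma_0$ is a product of affine permutations $\rho_1,\dots,\rho_j$
of the summands. As $\sigma_0$ has only two cycles, $j=2$. Moreover, either $q=2$, or one of the $\rho_i$ is a
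$q$-cycle and the other has two cycles of lengths prime to $q$.

Suppose that $q>2$. The barycentre of one of the latter cycles is a fixed point, so their lengths are 1 and $q-1$.
The linear parts of $\rho_1$, $\rho_2$ then have different orders. Hence the two summands are not isomorphic,
$G_W$ permutes them, and we are in the product case. Therefore $q=2$, $N=4$, and $\bar K$ is the Klein group.
Note that $\nu>2$, since otherwise $\bar K=G_W$.

Number the blocks by $i\in\Z/\nu$, so that $\sigma$ adds 1. The group $K$ is abelian. Let $U_i$ be the set of its
three non-trivial characters which occur on the $i$-th block. The vector $v_{B_i}$ affords the only character
$\lambda_i\in U_i$ trivial on $\sigma_0$. The group $G$ is transitive on
$\Lambda=\{(i,\lambda):\lambda\in U_i\}$. This action defines the covering $A\circ R$, where
$R$ is the cubic resolvent of $W$.

Since $\sigma_0$ is trivial on $\Lambda$, the covering $R$ has three simple poles $y_0,y_1,y_2$. They correspond to
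three cycles of $\sigma$ on $\Lambda$; let the cycle of $y_0$ consist of the pairs $(i,\lambda_i)$. The finite branch
cycles of $W$ have total index 4, and the index does not grow on passing to the resolvent. So $R$ has genus zero
and total index 4. Choose the coordinate $y$ with $y_0=\infty$, $y_1=1$, $y_2=-1$.

Call two elements of $\Lambda$ equivalent if they have the same character. Let $k$ be the size of the classes;
$k>1$ by (2). We obtain a decomposition $A\circ R=\Psi\circ D$ with $\deg D=k$. The cycle of $y_0$ is a union of
classes, so $D$ is totally ramified at $y_0$. It cannot be totally ramified at three points, so $D(y_1)=D(y_2)$.
The multiplicities of $D$ at $y_1,y_2$ are equal, because $A\circ R$ has poles of the same order there. Thus $k$
is even and we may take
$$D=(y^2-1)^{k/2}.$$

The only non-trivial deck transformation $y\to-y$ of $D$ gives an involution $J$ of $\Lambda$ which commutes with
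$G$ and preserves characters. It shifts the number of the block by $\nu/2$ on the cycle of $y_0$, and by $b$ and
$-b$ on the other two cycles, where $b\neq0$.

Join two blocks if they share a character. If $C$ is the union of the blocks in a connected component of this graph,
then $C$ is a block and $v_C\in V$. By (2) the graph is connected. We claim that
$$\nu\in\{4,6\}\qquad\hbox{and}\qquad 2b\neq0 \ \hbox{ in }\Z/\nu. \eqno(3)$$

Let $k=2$. Then the neighbours of $i$ are $i+\nu/2$ and $i\pm b$, and $G$ is transitive on the edges. Since the
graph is connected and $\nu>2$, we have $2b\neq0$. The edge $\{0,\nu/2\}$ lies in two quadrilaterals. So the edge
$\{0,b\}$ lies in some quadrilateral other than $0,\,b,\,b+\nu/2,\,\nu/2$. This forces $4b=0$ or $3b=\nu/2$. As $b$
and $\nu/2$ generate $\Z/\nu$, we get $\nu=4$ or $6$.

Let $k>2$. The multiplicities of $D$ at the poles of $R$ show that $U_{i+2\nu/k}=U_i$. Refine the equivalence on
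$\Lambda$ by requiring also that the sets $U_i$ be equal. The new class of a point of the cycle of $y_1$ still
contains $k/2>1$ points of this cycle. By the argument used for $D$, it meets the cycle of $y_2$ too. Its size divides
$k$, so the two equivalences coincide. By connectedness all the $U_i$ are one set $U$. Hence $k=\nu$ and
$\Lambda=\Z/\nu\times U$, and $\sigma$ acts on $U$ as a transposition.

Some finite branch cycle $g$ is then also a transposition on $U$. As $g\notin K$, it moves some block. Let $\lambda\in U$
be fixed by $g$. The lengths of the cycles of $g$ on $\Z/\nu\times\{\lambda\}$ are the multiplicities of $D$ in a fibre
over a point other than $0,\infty$. Only one critical point of $D$ lies in such a fibre, and it is simple. So $g$ is a transposition
on the blocks. Each of the $\nu-2$ fixed blocks gives a branch point of $R$. Hence $\nu\leq6$, and $\nu$ is even.

If $b=\nu/2$, then $G$ commutes with the shift of the blocks by $\nu/2$. All conjugates of $g$ then act on the blocks
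as transpositions $(i,i+\nu/2)$. So they commute modulo $K$, and hence on $U$. But they induce all three transpositions
of $U$. This proves (3).

Thus $\deg L=4\nu$ is 16 or 24, and theorem 2 is proved. \qed

\vskip 0.2cm
\noindent{\bf Remark.} Let $\Omega=S_4$, $\sigma(x)=(1234)\,x\,(123)$, $g(x)=x^{-1}$. The cycle types of $\sigma$, $g$,
$g\sigma$ are $12^2$, $2^71^{10}$, $4^52^2$, and $\langle\sigma,g\rangle$ contains all left and right translations. By the
Riemann existence theorem we obtain a Laurent polynomial $L$ of degree 24. The non-trivial blocks containing the identity
are the Klein group and $A_4$. Both meet the two cycles of $\sigma$. So $L$ is reduced, and cases 2), 3) are excluded by the
degrees of its right factors. The module $V$ is the space of matrix coefficients of the rotation group of the cube. Its
dimension is 9, whereas case 1) would give 18. So the degree 24 cannot be omitted from theorem 2.

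\subsection{Proofs of theorems 1 and 3.}
An indecomposable proper $L$ is reduced. By lemma 2, under the assumptions of theorem 1 we have $Q\in Z(L)$, and theorem 2
applies. The degree 24 arose only in section 2.7, where $L$ is decomposable. This proves theorem 1.

In theorem 3 write $P(\theta)=L(e^{i\theta})$. Then $L$ is reduced and is fixed by the conjugation
$R(z)\to\overline{R(1/\bar z)}$. By lemma 3, a), the ring $\C[W]$ of each right factor is stable under this conjugation.
So $W$ can be chosen real on $S^1$, and then the left factor is a real polynomial. If $L$ has a right factor of degree two, then
this factor is $\cos(\theta-\theta_0)$, and section 2.4 gives the result.

Otherwise we may assume that $L$ is minimal. Consider the involution $\xi$ of $\Omega$ which sends $x(t)$ to
$1/\overline{x(\bar t)}$ (the real structure is also used in \cite{abc}). It normalizes $G$, inverts $\sigma$, and
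interchanges $\Omega_0$ with $\Omega_\infty$. So $\langle\sigma,\xi\rangle$ is a regular dihedral group.

Suppose that $L$ is indecomposable. By a theorem of Wielandt \cite[\S 25]{wi}, a primitive group with a regular dihedral
subgroup is doubly transitive. This applies to $\langle G,\xi\rangle$. This group preserves $V$, since $\xi v=-v$. So $V$
consists of all vectors with zero sum, and $Z(L)=\C[L]$.

Suppose that $L=A(W)$ is decomposable. By lemmas 5 and 6 we are in the situation of section 2.7. Changing the sign of $L$ if
necessary, we may assume that $A^{-1}(t)$ has a real branch for large positive $t$. Give its block the number 0. Then $\xi$
acts on the blocks by $i\to-i$. On the block 0 it is an involution without fixed points, that is, an element of the Klein
group. Hence $\xi$ fixes the three points $(0,\lambda)$ of $\Lambda$. It commutes with $J$, because $J$ is the only non-trivial
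permutation of $\Lambda$ which commutes with $G$ and preserves characters. So $\xi$ fixes the block $b$, and $2b=0$. This
contradicts (3). \qed

\subsection{Proof of theorem 5.}
In the trigonometric case only 2) of theorem 3 needs an argument. Write $Q=Q_++Q_-$ with $Q_+$ even and $Q_-$ odd. Both $Q$ and
$Q^2$ are solutions, so their odd parts $Q_-$ and $2Q_+Q_-$ lie in $\C[W]$. Hence either $Q_-=0$ and $Q$ is a polynomial in
$\cos\theta$, or $Q_+\in\C(W)$ and $Q$ is a polynomial in $W$.

In the polynomial case we use \cite[Theorem 1.2]{p3}. It states that each solution lies in a sum of at most three rings
$\C[W_j]$, where the $W_j$ are right factors of $P$ with $W_j(a)=W_j(b)$. If there are two rings, then the fields
$\mathcal K_j=\C(W_j)$ have coprime degrees over $\mathcal K_0=\mathcal K_1\cap\mathcal K_2$. If there are three, then
$$W_1=T_{2k}(w),\qquad W_2=T_{2l}(w),\qquad W_3=S(T_{kl}(w)).$$
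Here $w$ is a polynomial in $z$, the $T_i$ are the Chebyshev polynomials, $k,l$ are odd and coprime, and $S$ is an odd polynomial.
There are finitely many such sums, and $Q+\lambda Q^2$ is a solution for every $\lambda$. So $Q$ and $Q^2$ lie in the same sum.

For two rings write $Q=Q_1+Q_2$ with $Q_j\in\mathcal K_j$. Then $Q_1Q_2\in\mathcal K_1+\mathcal K_2$. The fields are linearly
disjoint over $\mathcal K_0$, so $Q_1$ or $Q_2$ lies in $\mathcal K_0$. Hence $Q$ lies in $\C[W_2]$ or in $\C[W_1]$.

For three rings, the parity argument above, in the variable $w$, shows that either $Q\in\C[W_3]$ or $Q$ is even in $w$.
In the latter case $Q$ and $Q^2$ lie in $\C[W_1]+\C[W_2]$, because $W_3^2\in\C[T_{2kl}(w)]$. We are then back in the case of
two rings. \qed

\end{document}
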